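\documentclass[a4paper,USenglish,cleveref,autoref,thm-restate]{lipics-v2021}

\usepackage[algoruled,vlined,linesnumbered]{algorithm2e}

\newcommand*{\A}{\mathcal{A}}
\newcommand*{\B}{\mathcal{B}}
\newcommand*{\C}{\mathcal{C}}
\newcommand*{\D}{\mathcal{D}}
\newcommand*{\R}{\mathcal{R}}
\newcommand*{\Otilde}{\widetilde{O}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Exact Distance Sensitivity Oracles with Quasi-Polylogarithmic Query Time}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\nolinenumbers
\hideLIPIcs

\begin{document}

\maketitle

\begin{abstract}
	An $f$\emph{-fault-tolerant distance sensitivity oracle} ($f$-DSO) preprocesses a graph $G$ on $n$ vertices.
	Given two vertices and a set $F$ of at most $f$ failing edges or vertices,
	it reports their distance in $G{-}F$.
	Replacement path coverings, a standard tool for building such oracles, necessarily have size exponential in $f$.
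	The exact oracles of Duan and Ren [STOC'22] and Dey and Gupta [STOC'24] are small,
	but their query time is exponential in $f$ and they need $G$ to be undirected.
	The algebraic oracles for directed graphs need at least linear query time.

	We show that the dependence on $f$ can be made almost polynomial.
	For directed graphs with positive real weights and any $f$,
	we give an exact $f$-DSO with query time $(f \log n)^{O((\log\log n)^3)}$
	and preprocessing time $n^{O((\log\log n)^3)}$.
	For $f = n^{\varepsilon}$, the preprocessing is polynomial and the query time is $f^{O(\log^3 (1/\varepsilon))}$.

	We also prove a deterministic trade-off.
	For every constant $\ell$, space $n^{O(\ell)}$ suffices for query time
	$\exp\big(O((\log n)^{1/\ell} (\log (f \log n))^{1-1/\ell})\big)$.
	For polylogarithmically many failures, this is polynomial space with query time $2^{(\log n)^{\delta}}$
	for any constant $\delta > 0$.
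\end{abstract}

\section{Introduction}
\label{sec:intro}

Links and nodes of a network fail, but usually only a small part of the network is down at any one time.
It is wasteful to run a shortest-path algorithm on the whole graph after each such event.
A \emph{sensitivity oracle} instead preprocesses the intact graph once
and then answers questions about any small set of failures.
Ideally, the time for an answer is governed by the number of failures and hardly depends on the size of the graph.
This has been achieved for reachability~\cite{BrSa19} and, more recently,
for constant-factor approximations of distances in undirected graphs~\cite{HLRS26}.
This paper is about exact distances.

\begin{definition}[distance sensitivity oracle]
\label{def:DSO}
	Let $G = (V,E)$ be a graph and $f$ a positive integer.
	An $f$\emph{-DSO} for $G$ is a data structure that receives
	a set $F \subseteq V \cup E$ with $|F| \le f$ and vertices $s,t \in V{\setminus}F$.
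	It returns the length $d(s,t,F)$ of a shortest $s$-$t$-path in $G{-}F$.
	Such a path is a \emph{replacement path}.
\end{definition}

For one and two failures, there are oracles of near-quadratic size
with at most logarithmic query time~\cite{DTCR08,DuPe09}.
Weimann and Yuster~\cite{WY13} were the first to treat more failures exactly.
Their tool, later named \emph{replacement path covering}~\cite{KaPa24},
is a family of subgraphs that preserves all replacement paths with at most $L$ edges.
Bilò, Chechik, Choudhary, Cohen, and Schirneck~\cite{BCCCS26} derandomized a tree-shaped covering
in which the subgraphs relevant to $F$ are found quickly, and they improved the bounds on the number of subgraphs.
For $f = O(L)$, that number is now known to be $\binom{L+f}{f}$,
up to factors polynomial in $f$ and $\log n$~\cite{BCCS26}.
An oracle that stores a covering therefore cannot avoid an exponential dependence on $f$.

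Two other approaches are known.
Duan and Ren~\cite{DuRe22} and Dey and Gupta~\cite{DeGu24} obtain polynomial space
for edge failures in undirected graphs, but their query times are at least $f^{\Omega(f)}$.
The algebraic oracles of van den Brand and Saranurak~\cite{BrSa19} and Karczmarz and Sankowski~\cite{KaSa23}
are polynomial in $f$ and apply to directed graphs.
They need small integer weights and at least linear time per query.
We are not aware of a published exact oracle of size $n^{o(f)}$ that has sublinear query time
for $f = \log n$, even in unweighted undirected graphs.

Our first result gives a query time that is almost polynomial in $f$ and $\log n$, for every $f$.
To state it, we put\footnote{%
	We write $n$ for the number of vertices. Logarithms have base $2$ unless indicated,
	and $\Otilde(\cdot)$ hides factors polylogarithmic in $n$.
	The constants in all $O(\cdot)$-terms are absolute.}
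\begin{equation*}
	\phi = f \log n \qquad\text{and}\qquad k = \max\big\{2, \lceil \log_\phi n \rceil\big\}.
\end{equation*}
Note that $k = O(\log n)$ always holds and that $k$ is a constant if $f$ is polynomial in $n$.
\autoref{table:results} compares our bounds with the earlier ones.

\begin{table}[t]
\caption{Exact $f$-DSOs for arbitrary $f$.
Where $W$ appears, weights are integers of absolute value at most $W$.
The parameters $\alpha$ and $\mu$ lie in $[0,1]$, and $\omega$ is the matrix multiplication exponent.
The bound of~\cite{WY13} needs $f = O(\log n/\log\log n)$.}
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}cccc@{}}
\textbf{Space} & \textbf{Query Time} & \textbf{Graphs} & \textbf{Reference}\\
\noalign{\hrule height 1pt}
$\Otilde(n^{3-\alpha})$ & $\Otilde(n^{2-2(1-\alpha)/f})$ & directed & \cite{WY13}\\
$\Otilde(W n^{2+\mu})$ & $\Otilde(W n^{2-\mu} f^2 + W n f^{\omega})$ & directed & \cite{BrSa19}\\
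$\Otilde(n^2)$ & $\Otilde(n f^{\omega-1})$ & directed, unweighted & \cite{KaSa23}\\
$O(f n^4)$ & $f^{O(f)}$ & undirected & \cite{DuRe22}\\
$O(f^4 n^2 \log^2 (nW))$ & $(f \log (nW))^{O(f^2)}$ & undirected & \cite{DeGu24}\\
\hline
$n^{O(\log^3 k)}$ & $(f \log n)^{O(\log^3 k)}$ & directed & \autoref{thm:rand}\\
$n^{O(\ell)}$ & $(f \log n)^{O(\ell^3 k^{1/\ell})}$ & directed & \autoref{thm:det}
\end{tabular}
\label{table:results}
\end{table}

\begin{theorem}
\label{thm:rand}
	Let $G$ be a directed graph with positive real edge weights and let $f$ be a positive integer.
	A randomized algorithm constructs in time $n^{O(\log^3 k)}$
	an $f$-DSO for $G$ with query time $\phi^{O(\log^3 k)}$.
	With probability at least $1-1/n$, the oracle answers all queries correctly.
\end{theorem}

The space can be reduced if we allow the preprocessing to enumerate all failure sets,
as is also done in~\cite{BCCCS26,DeGu24,DuRe22}.
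The resulting construction is deterministic.

\begin{theorem}
\label{thm:det}
	Let $G$ and $f$ be as in~\autoref{thm:rand} and let $\ell$ be an integer with $1 \le \ell \le \lceil \log k \rceil$.
	There is a deterministic $f$-DSO for $G$ with space $n^{O(\ell)}$
	and query time $\phi^{O(\ell^3 k^{1/\ell})}$.
	It can be constructed in time $n^{O(f+\ell)}$.
\end{theorem}

\noindent
We spell out the two theorems for the most natural ranges of $f$.

\begin{corollary}
\label{cor:ranges}
	Let $G$ be as in~\autoref{thm:rand}.
	\begin{enumerate}
		\item Let $f = n^{\varepsilon}$ for a constant $0 < \varepsilon \le 1/2$.
			Polynomial preprocessing time suffices for query time $f^{O(\log^3 (1/\varepsilon))}$.
		\item Let $f$ be polylogarithmic in $n$.
			For every constant $\delta > 0$, polynomial space suffices for query time $2^{O((\log n)^{\delta})}$.
			Space $n^{O(\log\log n)}$ suffices for query time $2^{O((\log\log n)^4)}$.
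	\end{enumerate}
\end{corollary}

We fall short of the ideal oracle, with near-quadratic space and query time $\phi^{O(1)}$, in two ways.
The exponent of our query time grows with $k$, although only polylogarithmically.
The exponent of our space bound is a large constant even for small $\ell$,
and it is $O(\log k)$ at the best query time.
For constant $f$ and edge failures in undirected graphs, the oracles in~\cite{DeGu24,DuRe22} remain preferable.
We leave open whether query time $\phi^{O(1)}$ is possible in polynomial space.
A first step would be to reach query time $\phi^{\operatorname{poly}(\log k)}$ in such space.
\vspace*{.5em}

\noindent
\textbf{Outline.}
\autoref{sec:overview} explains the main ideas.
\autoref{sec:det} describes the oracle and proves~\autoref{thm:det}.
\autoref{sec:rand} replaces one of its components by an efficient randomized version, which gives~\autoref{thm:rand}.

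\section{Overview}
\label{sec:overview}

A replacement path covering has to contain each replacement path in one piece.
We only ask that the query algorithm can \emph{cut} the path into pieces whose lengths are stored.
It collects a small set of upper bounds on distances in $G{-}F$, including exact ones for all these pieces,
and finishes with Dijkstra's algorithm on the collected values.
\vspace*{.5em}

\noindent
\textbf{Pivots and keys.}
Every $u$-$v$-path that is shorter than the replacement path contains a failure.
Duan and Ren~\cite{DuRe22} use this fact to find vertices on an unknown replacement path.
We apply it to the shorter half of all replacement paths from $u$ to $v$, taken over all failure sets.
If the path we are looking for is in the longer half, then the whole shorter half is destroyed.
Some failure must then belong to the set $W$ of vertices that lie on many paths of the shorter half.

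The preprocessing can use $W$ in two ways.
It can store one vertex of $W$ as a \emph{pivot}, a place where to cut.
This takes care of the many paths through that vertex.
Or it can wait for the query to supply a failure $x \in W$ and use $x$ as a \emph{key}
to a smaller data structure that serves only the pairs whose set $W$ contains $x$.
Vertices shared by many pairs make good pivots, since few of them suffice.
The other vertices make good keys, since they leave few pairs.
A similar separation of congested vertices is used for dynamic shortest paths~\cite{ACK17,PGWN20},
and branching on failures is the idea behind the trees in~\cite{CCFK17}.

The result is a \emph{pivot tree}.
For $N$ pairs and a parameter $q$, it has depth $O(q)$ and about $N^{1/q}$ pivots per node.
A query visits $\phi^{O(q)}$ nodes.
One tree for all pairs is already an oracle:
cut the replacement path at all pivots of the visited nodes.
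Its best query time is $\exp(O(\sqrt{\log n \log \phi}))$.
To do better, we need much smaller depth and cannot afford to list the pivots.
\vspace*{.5em}

\noindent
\textbf{Shrinking the set of endpoints.}
Suppose both endpoints $u,v$ of a piece lie in a known set $S$.
We want to cut it into pieces whose endpoints lie in known sets of size about $\sqrt{|S|}$.
After $\log k$ such steps, the sets are small enough to be listed.
A shallow pivot tree for $S \times S$ supplies a vertex $z$ on the path that belongs to a small set.
However, the piece from $u$ to $z$ still has the old endpoint $u$.
Cutting it again gives another vertex closer to $u$, and so on.
This run may be as long as the path itself, and each cut multiplies the query time by the number of candidates.
\vspace*{.5em}

\noindent
\textbf{Two partitions at once.}
Our main idea is to choose pivots that are few in two senses simultaneously.
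Arrange the pairs in a matrix with one row per first vertex and one column per second vertex.
We construct pivot trees in which every row has few pivots, and so does every column.

The bound for the rows stops the run.
After each cut, the number of possible second vertices in row $u$ drops to a root of what it was.
After $\log k$ cuts, they can all be listed from $u$ and the failures alone.
The query starts the run at the \emph{first} listed vertex on the path, so the run must end before another one appears.
The bound for the columns makes the run useful.
It says that each new cut vertex is one of few candidates once the previous one is known.
So if the first cut vertex belongs to a small set, then so do all the others,
and these sets do not depend on $u$.

\section{Deterministic Distance Sensitivity Oracles}
\label{sec:det}

\subsection{Preliminaries}
\label{sec:prelims}

Let $G = (V,E)$ be a simple directed graph.
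An undirected edge is replaced by two opposite edges, which at most doubles $f$.
We assume that $n \ge 4$ is a power of two and $f \le n^2$.
Hence, $\phi \ge 2$ and $n \le \phi^k \le n^{O(1)}$.
Path lengths are added and compared in constant time.
We break ties among paths as if the $i$-th edge had an additional infinitesimal weight $\eta^i$.
Shortest paths are then unique in every subgraph and closed under taking subpaths.

A \emph{pair} is an ordered pair of distinct vertices.
For a pair $p = (u,v)$ with $u,v \notin F$, let $d(p,F) = d(u,v,F)$
and let $P(p,F)$ be the replacement path, if there is one.
A path is \emph{proper} if it has at least two edges.
Its \emph{interior} consists of all its vertices except the two ends.
Let $X_F$ contain the vertices in $F$ and the endpoints of the edges in $F$, so $|X_F| \le 2f$.
A proper $u$-$v$-path whose interior avoids $X_F$ is a path in $G{-}F$.

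\begin{definition}[certificate]
\label{def:certificate}
	A \emph{certificate} for the pair $p = (u,v)$ consists of a value $\theta \in \mathbb{R} \cup \{\infty\}$
	and a set $W \subseteq V$ with the following property.
	For every failure set $F$ with $u,v \notin F$ and $W \cap X_F = \emptyset$, we have $d(p,F) \le \theta$.
\end{definition}

Below, $J = \phi^{O(1)}$ is a fixed, sufficiently large power of $\phi$.

\begin{definition}[pivot tree]
\label{def:pivot-tree}
	Let $\A$ be a set of pairs and $q$ a positive integer.
	For $i \in \{1,2\}$, let $\Pi_i$ be a partition of $\A$ into classes of size at most $\sigma_i$.
	A \emph{pivot tree} is a rooted tree in which each node $\nu$ has a set $\A_\nu \subseteq \A$
	and, for each $p \in \A_\nu$, a set $Z_\nu(p) \subseteq V$ of \emph{pivots} that does not contain the two vertices of $p$.
	We put $Z_\nu(p) = \emptyset$ for $p \notin \A_\nu$ and $Z_\nu(\C) = \bigcup_{p \in \C} Z_\nu(p)$.
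	The following properties hold.
	\begin{enumerate}
		\item For all $\nu$, $p$, and $\C \in \Pi_i$, we have $|Z_\nu(p)| \le J$ and $|Z_\nu(\C)| \le J \sigma_i^{1/q}$.
		\item Each failure set $F$ determines $\phi^{O(q)}$ \emph{active} nodes, which can be listed in time $\phi^{O(q)}$.
			Given also a pair $p \in \A$ of vertices outside $F$,
			an \emph{estimate} $\widehat{d}(p) \ge d(p,F)$ can be computed in time $\phi^{O(q)}$.
		\item If $\widehat{d}(p) \neq d(p,F)$, then there is an active node $\nu$
			such that $Z_\nu(p)$ meets the interior of $P(p,F)$.
	\end{enumerate}
\end{definition}

Both of our constructions of pivot trees have the same outline.
The root has $\A_\nu = \A$.
Each node carries two bounds $\beta_1, \beta_2$, equal to $\sigma_1, \sigma_2$ at the root,
such that every class of $\Pi_i$ has at most $\beta_i$ pairs in $\A_\nu$.
The node uses the thresholds
\begin{equation*}
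	\Delta_i = \beta_i/\sigma_i^{1/q}.
\end{equation*}
Each child has a \emph{type} $i \in \{1,2\}$ and contains fewer than $\Delta_i$ pairs from every class of $\Pi_i$.
Its bounds are those of the parent with $\beta_i$ replaced by $\Delta_i$.
Empty children are discarded.
After $q$ steps of the same type, a class would have fewer than one pair, so the depth is less than $2q$.

A node stores $\phi^{O(1)}$ certificates for each of its pairs.
It also stores, for each $x \in V$, a list of $\phi^{O(1)}$ children that are \emph{selected} by $x$.
The root is active, and a child of an active node is active if it is selected by some $x \in X_F$.
The estimate $\widehat{d}(p)$ is the least $\theta$ among the certificates $(\theta,W)$ for $p$
at active nodes with $W \cap X_F = \emptyset$.
If $p$ is an edge of $G{-}F$, its weight is included in this minimum.
With all sets stored as arrays, a node takes $n^{O(1)}$ space and Property~2 holds.
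Property~3 is immediate if $P(p,F)$ is a single edge or does not exist.
For proper paths, it follows by applying the next condition to a deepest active node that contains $p$.

\begin{quote}
	$(\ast)$ \emph{Let $p \in \A_\nu$ and let $P(p,F)$ be proper.
	Then $Z_\nu(p)$ meets the interior of $P(p,F)$,
	or $\nu$ has a certificate $(\theta,W)$ for $p$ with $\theta \le d(p,F)$ and $W \cap X_F = \emptyset$,
	or $p$ belongs to a child of $\nu$ that is selected by some $x \in X_F$.}
\end{quote}

\subsection{Pivot Trees}
\label{sec:pivot-trees}

This subsection proves the following lemma.

\begin{lemma}
\label{lem:det-tree}
	For all $\A$, $\Pi_1$, $\Pi_2$, and $q$, there is a pivot tree with $|\A|^{O(1)} \phi^{O(q)}$ nodes.
	It can be constructed deterministically in time $n^{O(f)}$ per node.
\end{lemma}

We first turn the observation from~\autoref{sec:overview} into a certificate.

\begin{lemma}
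\label{lem:median}
	Let $\R$ be a non-empty set of proper paths for the pair $p$ and let $m = \lceil 24 f \ln n \rceil$.
	There is a certificate $(\theta,W)$ for $p$ with the following properties.
	\begin{enumerate}
		\item At least half of the paths in $\R$ have length at least $\theta$.
		\item Each vertex of $W$ is interior to at least $|\R|/(8f)$ paths in $\R$.
		\item There is a list of $m$ paths from $\R$ such that $W$ consists of the vertices
			that are interior to at least $m/(2f)$ entries of the list.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Let $\R'$ consist of the $\lceil |\R|/2 \rceil$ shortest paths in $\R$ and let $\theta$ be the largest of their lengths.
	Draw $m$ paths from $\R'$ uniformly and independently, and define $W$ as in the third clause.
	A vertex that is interior to fewer than $|\R'|/(4f)$ paths of $\R'$ belongs to $W$
	with probability at most $e^{-m/(12f)} \le n^{-2}$ by a Chernoff bound.
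	So there is a list for which the second clause holds, and the method of conditional expectations finds one.
	If $W \cap X_F = \emptyset$, then the at most $2f$ vertices of $X_F$ are interior to fewer than $m$ entries in total.
	Some entry is thus a path in $G{-}F$, and its length is at most $\theta$.
\end{proof}

The third clause will bound the number of children.
The \emph{trace} of a vertex on a list of paths is the set of entries to which it is interior.
The next lemma builds on the small VC-dimension of unique shortest paths~\cite{ADFGW11,FNS14}.

\begin{lemma}
\label{lem:traces}
	The vertices of $G$ have at most $(fM)^{O(1)}$ different traces on any list of $M \ge 2$ replacement paths.
\end{lemma}

\begin{proof}
	Let $X$ be the union of the sets $X_F$ over the $M$ failure sets that define the paths, so $|X| \le 2fM$.
	Removing $X$ splits the interiors into $M' \le M(2fM+1)$ segments.
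	Each segment is the unique shortest path between its ends in $G{-}X$.
	The trace of a vertex outside $X$ is determined by the segments that contain it.

	Two segments that both visit a vertex $a$ before a vertex $b$ agree between $a$ and $b$.
	We claim that the segments shatter no set of four vertices.
	Otherwise, let $a,b,c,d$ appear in this order on a segment.
	A segment that contains $a$ but not $b$ can visit $c$ and $d$ only before $a$.
	So the segment that meets the set in $\{a,c,d\}$ has the order $c,d,a$ or $d,c,a$.
	In the first case, every segment that visits $c$ before $a$ contains $d$, and none meets the set in $\{a,c\}$.
	In the second case, none meets it in $\{a,d\}$.

	It follows that the vertices cannot realize all membership patterns on $16$ segments.
	Indeed, indexing those segments by the subsets of a four-element set would give four shattered vertices.
	By the Sauer--Shelah lemma, the number of patterns on all segments is at most $\sum_{j \le 15} \binom{M'}{j}$.
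	The vertices in $X$ add at most $2fM$ traces.
\end{proof}

\begin{proof}[Proof of~\autoref{lem:det-tree}]
	We describe a node $\nu$.
	For $p \in \A_\nu$, let $\R(p)$ initially contain all proper replacement paths for $p$, over all failure sets.
	There are $n^{O(f)}$ of them.
	We work in rounds until all sets $\R(p)$ are empty.
	At the start of a round, let $\B$ be the set of pairs with $\R(p) \neq \emptyset$
	and apply~\autoref{lem:median} to each of them to get $(\theta_p,W_p)$.
	We write $\B(x) = \{p \in \B \mid x \in W_p\}$ for the current set $\B$.

	\emph{Pivots.}
	A \emph{core} is a non-empty set of pairs that, for both $i$,
	meets every class of $\Pi_i$ in either no pair or at least $\Delta_i$ pairs.
	As long as some $\B(x)$ contains a core, do the following for each pair $p$ in that core.
	Add $x$ to $Z_\nu(p)$, delete the paths through $x$ from $\R(p)$, and remove $p$ from $\B$.
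	A class of $\Pi_i$ loses at least $\Delta_i$ pairs whenever it receives a pivot.
	It therefore receives at most $\beta_i/\Delta_i = \sigma_i^{1/q}$ pivots in this round.

	\emph{Certificates.}
	For every pair $p$ that remains in $\B$, store $(\theta_p,W_p)$
	and delete all paths of length at least $\theta_p$ from $\R(p)$.
	Each non-empty $\R(p)$ has now lost at least a $1/(8f)$ fraction of its paths.
	So there are $O(f^2 \log n)$ rounds, which proves Property~1.

	\emph{Children.}
	No $\B(x)$ contains a core anymore.
	We can thus empty a copy of $\B(x)$ by repeatedly choosing a class, of some $\Pi_i$,
	that has between one and fewer than $\Delta_i$ remaining pairs, and moving these pairs to a set $\B_i(x)$.
	(If this peeling gets stuck, what remains is a core. This is also how cores are found.)
	Each class is chosen at most once.
	Hence, $\B(x) = \B_1(x) \cup \B_2(x)$ and $\B_i(x)$ has fewer than $\Delta_i$ pairs in every class of $\Pi_i$.

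	Making each $\B_i(x)$ a child would create too many nodes.
	We use the standard chaining decomposition of a set system, see~\cite{Mat99}.
	Let $b = |\B| \ge 1$ and $H = \lfloor \log b \rfloor + 1$.
	The \emph{difference} of two vertices $x,x'$ is $|\B(x) \mathbin{\triangle} \B(x')|$.
	For $0 \le h \le H$, let $V_h$ be a maximal set of vertices with pairwise differences larger than $b/2^h$.
	A random sample of $O(2^h \log n)$ pairs from $\B$ meets
	all the sets $\B(x) \mathbin{\triangle} \B(x')$ with distinct $x,x' \in V_h$ with positive probability.
	By the third clause of~\autoref{lem:median},
	the vertices in $V_h$ then have different traces on a list of $O(2^h m \log n)$ replacement paths.
	\autoref{lem:traces} gives $|V_h| \le (2^h \phi)^c$ for an absolute constant $c \ge 1$.

	For $h \ge 1$ and $y \in V_h$, fix a predecessor $y^- \in V_{h-1}$ whose difference to $y$ is at most $b/2^{h-1}$.
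	For each $h$, $y \in V_h$, and $i$, create a child of type $i$ with the pairs $\B_i(y){\setminus}\B(y^-)$,
	where nothing is subtracted for $h = 0$.
	It has at most $b/2^{h-1}$ pairs.
	Every $x \in V$ has some $x_H \in V_H$ with $\B(x_H) = \B(x)$.
	Let $x_{H-1}, \dots, x_0$ be the successive predecessors of $x_H$.
	The vertex $x$ selects the two children of each $x_h$.
	If $p \in \B(x)$, then $p$ belongs to one of them, namely for the least $h$ with $p \in \B(x_h)$.

	To verify $(\ast)$, consider the round in which $P(p,F)$ is deleted from $\R(p)$.
	Either it contains a pivot, or $\theta_p \le d(p,F)$ and the certificate is stored.
	In the latter case, $W_p$ avoids $X_F$ or $p \in \B(x)$ for some $x \in X_F$.

	Finally, summing over the rounds, the children $\mu$ of $\nu$ satisfy
	\begin{equation*}
		\sum_{\mu} |\A_\mu|^c
		\le O(f^2 \log n) \cdot \sum_{h \le 2\log n + 1} 2\,(2^h \phi)^c \left(\frac{|\A_\nu|}{2^{h-1}}\right)^{c}
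		= \phi^{O(1)} |\A_\nu|^c.
	\end{equation*}
	All nodes are non-empty and the depth is less than $2q$, so there are at most $|\A|^c \phi^{O(q)}$ of them.
\end{proof}

\subsection{The Data Structure}
\label{sec:structure}

We fix the parameters
\begin{equation*}
	\rho = \lceil k^{1/\ell} \rceil \ge 2, \qquad q = (\ell+2) \rho, \qquad K = J^2 \phi, \qquad \Gamma = 2 J^{\ell+1} K.
\end{equation*}
All pivot trees below use this value of $q$.
Let $r_0 = n_0 = n$ and define $r_{i+1} = J r_i^{1/q}$ as well as $n_{j+1} = \Gamma n_j^{1/\rho}$.
Induction and $q \ge \rho \ge 2$ show
\begin{equation}
\label{eq:sizes}
	r_i \le J^2 n^{1/\rho^i} \qquad\text{and}\qquad n_j \le \Gamma^2 n^{1/\rho^j}.
\end{equation}
Due to $n^{1/\rho^\ell} \le n^{1/k} \le \phi$, we get $r_\ell \le K$ and $n_\ell = \phi^{O(\ell)}$.

The oracle is a hierarchy of \emph{blocks}.
A block $\D$ of level $j \in \{0, \dots, \ell\}$ belongs to a set $S \subseteq V$ of size at most $n_j$.
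The top block has level $0$ and $S = V$.
In a set of pairs, \emph{row} $u$ consists of the pairs with first vertex $u$
and \emph{column} $v$ of those with second vertex $v$.
The \emph{trivial} partition has a single class.
A block has the following parts.
At level $\ell$, only the first one is present.
\vspace*{.5em}

\noindent
\textbf{Opening tree.}
This is a pivot tree for all pairs in $S \times S$ in which both partitions are trivial.
For each of its nodes $\nu$, the set $C_\nu = Z_\nu(\A_\nu)$ of all pivots is called a \emph{cluster}.
It has at most $J n_j^{2/q}$ vertices.
\vspace*{.5em}

\noindent
\textbf{Forward cascade.}
The cascade consists of pivot trees in stages $0, \dots, \ell$.
Stage $0$ has a single tree $T_0$ for all pairs in $S \times V$.
For every node $\nu$ of a tree in a stage $i < \ell$, there is a tree $T^\nu$ in stage $i+1$ for the pairs
\begin{equation*}
	\{ (u,z) \mid z \in Z_\nu(u,v) \text{ for some } v \}.
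\end{equation*}
In the stages $i < \ell$, the two partitions are the rows and the columns, with $\sigma_1 = r_i$ and $\sigma_2 = n_j$.
In stage $\ell$, they are the rows and the trivial partition, with $\sigma_1 = r_\ell$ and $\sigma_2 = n_j r_\ell$.
These bounds are valid because all first vertices lie in $S$
and because, by Property~1, a row in stage $i$ has at most $J r_i^{1/q} = r_{i+1}$ pivots at any node.

For a node $\nu$ in stage $\ell$, we again call $C_\nu = Z_\nu(\A_\nu)$ a cluster.
It has at most $J (n_j K)^{1/q}$ vertices, and at most $JK$ of them are pivots of any given row.
For a node $\nu$ in an earlier stage and $C \subseteq V$,
let $\nu(C)$ be the set of all pivots at $\nu$ of the columns $v \in C$.
Property~1 gives
\begin{equation}
\label{eq:growth}
	|\nu(C)| \le J n_j^{1/q} \cdot |C|.
\end{equation}

\noindent
\textbf{Backward cascade.}
This is the forward cascade of the graph with all edges reversed.
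\vspace*{.5em}

\noindent
\textbf{Child blocks.}
There are two kinds of children, both of level $j+1$.
\begin{enumerate}
	\item For any two clusters $C$ and $C'$, there is a child for the set $C \cup C'$.
	\item Let $C_0$ be a cluster and $\nu_i$ a node in a stage $i < \ell$ of one of the cascades.
		Let $\nu_0, \dots, \nu_i$ be the nodes that lead to it,
		meaning that $\nu_0$ is in $T_0$ and $\nu_{a+1}$ is in $T^{\nu_a}$.
		Put $C_{a+1} = \nu_a(C_a)$ for $a \le i$.
		There is a child for the set $C_i \cup C_{i+1}$.
\end{enumerate}
We write $\D[C \cup C']$ and $\D[C_i \cup C_{i+1}]$ for these children.
They are addressed by the nodes that define them, and so are the sets $C_a$.
The query algorithm does not need to write the sets down.
Every cluster has at most $JK n_j^{2/q}$ vertices.
By (\ref{eq:growth}), the set of any child has size at most
\begin{equation*}
	2 \cdot JK n_j^{2/q} \cdot \big(J n_j^{1/q}\big)^{\ell} = \Gamma n_j^{1/\rho} = n_{j+1},
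\end{equation*}
as required for level $j+1$.

\subsection{Query Algorithm}
\label{sec:query}

Fix a query $(s,t,F)$.
A node of a tree $T^\nu$ is \emph{active in its cascade} if it is active in $T^\nu$ and $\nu$ is active in the cascade.
For the nodes of $T_0$, this is the same as being active in $T_0$.
From now on, the word ``active'' has this meaning for all nodes of cascades.
The top block is active.
A child of an active block is active if all nodes that define it are active.

A \emph{landmark} is a vertex in a cluster $C_\nu$,
where $\nu$ is an active node of the opening tree of an active block of level $\ell$.
The set $\Lambda$ of landmarks depends only on $F$.
The query algorithm computes $\Lambda$ and calls the procedure \textsc{Solve} of~\autoref{alg:query}
with the top block for every pair of vertices in $\Lambda \cup \{s,t\}$.
Each estimate recorded during these calls becomes a weighted edge of an auxiliary graph $G^*$.
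The answer is the distance from $s$ to $t$ in $G^*$.

\begin{algorithm}[t]
\caption{The query procedures for the failure set $F$.
A call is skipped if its two vertices are equal or if one of them is in $F$.}
\label{alg:query}
\SetKwProg{Proc}{procedure}{}{}
\Proc{\textsc{Solve}$(\D,u,v)$}{
	record the estimate of the opening tree of $\D$ for $(u,v)$\;
	\lIf{\textup{$\D$ has level $\ell$}}{\Return}
	\ForEach{\textup{active node $\nu$ of the opening tree and $z \in Z_\nu(u,v)$}}{
		\textsc{Sweep}$(\D,u,z,C_\nu)$ with the forward cascade\;
		\textsc{Sweep}$(\D,v,z,C_\nu)$ with the backward cascade\;
	}
}
\Proc{\textsc{Sweep}$(\D,u,z,C)$}{
	\textsc{Descend}$(\D,T_0,u,z,C)$\;
	\ForEach{\textup{active node $\nu$ in stage $\ell$ and pivot $y$ of row $u$ at $\nu$}\label{line:listed}}{
		\textsc{Solve}$(\D[C_\nu \cup C],y,z)$\;
		\textsc{Descend}$(\D,T_0,u,y,C_\nu)$\;
	}
}
\Proc{\textsc{Descend}$(\D,T,u,y,C)$}{
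	record the estimate of $T$ for $(u,y)$\;
	\lIf{\textup{$T$ is in stage $\ell$}}{\Return}
	\ForEach{\textup{active node $\nu$ of $T$ and $y' \in Z_\nu(u,y)$}}{
		\textsc{Solve}$(\D[C \cup \nu(C)],y',y)$\;
		\textsc{Descend}$(\D,T^\nu,u,y',\nu(C))$\;
	}
}
\end{algorithm}

The procedures \textsc{Sweep} and \textsc{Descend} are written for the forward cascade.
With the backward cascade, the two vertices are exchanged in every recorded estimate and in every call to \textsc{Solve}.
Observe that the last vertex argument of \textsc{Sweep} and \textsc{Descend} always lies in $C$.
Hence, \textsc{Solve} is only called with an active block whose set contains both vertices.
Also, the pair $(u,y)$ in \textsc{Descend} always belongs to the set of pairs for which $T$ was built.

\subsection{Correctness and Analysis}
\label{sec:analysis}

No estimate is smaller than the true distance, so distances in $G^*$ are never smaller than those in $G{-}F$.
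We call a pair \emph{resolved} if its two distances are equal.
If a vertex $z$ lies in the interior of $P((u,v),F)$ and both $(u,z)$ and $(z,v)$ are resolved, then so is $(u,v)$.

\begin{lemma}
\label{lem:solve}
	Suppose that the query algorithm executes \textsc{Solve}$(\D,u,v)$
	and that $P = P((u,v),F)$ exists and has no landmark in its interior.
	Then $(u,v)$ is resolved.
\end{lemma}

\begin{proof}
	We use induction on the level of $\D$, from $\ell$ down to $0$.
	If the opening tree gives the exact estimate, we are done.
	Otherwise, Property~3 yields an active node of that tree with a pivot $z$ of $(u,v)$ in the interior of $P$.
	At level $\ell$, this pivot would be a landmark.
	So the level is less than $\ell$ and both sweeps are executed for $z$.
	By symmetry, it suffices to show that $(u,z)$ is resolved.
	Every subpath of $P$ is a replacement path without interior landmarks.
	By induction, any pair of vertices that appear in this order on $P$ is resolved if it is passed to a child block.

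	Let $Y$ be the set of all vertices $y$ enumerated in \autoref{line:listed}.
	Let $y_0$ be the first vertex after $u$ on $P$ that belongs to $Y \cup \{z\}$.
	If $y_0 \neq z$, then $(y_0,z)$ is passed to a child block.
	It remains to resolve $(u,y_0)$.
	In both cases, \textsc{Descend} is called with $T_0$ and $y_0$.

	Suppose that \textsc{Descend} is called with a tree $T_i$ in stage $i$
	and a vertex $y_i$ on $P$ that comes after $u$ but not after $y_0$.
	If $T_i$ gives the exact estimate, then $(u,y_i)$ is resolved.
	If not, Property~3 yields an active node $\nu$ of $T_i$
	and a pivot $y_{i+1} \in Z_\nu(u,y_i)$ strictly between $u$ and $y_i$ on $P$.
	For $i = \ell$, this would put $y_{i+1}$ in $Y$, against the choice of $y_0$.
	So $i < \ell$, the pair $(y_{i+1},y_i)$ is passed to a child block,
	and \textsc{Descend} is called with $T_{i+1} = T^\nu$ and $y_{i+1}$.

	This process stops at some $i \le \ell$ with $(u,y_i)$ resolved.
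	The pairs $(y_i,y_{i-1}), \dots, (y_1,y_0)$ are resolved as well, and hence so is $(u,y_0)$.
\end{proof}

\begin{proof}[Proof of~\autoref{thm:det}]
	If $P((s,t),F)$ exists, cut it at all its landmarks.
	\autoref{lem:solve} applies to each piece, so the answer is $d(s,t,F)$.
	If the path does not exist, the answer is $\infty$.

	\emph{Query time.}
	A block has $\phi^{O(q\ell)}$ active nodes, since a cascade has $\ell+1$ stages.
	It thus has $\phi^{O(q\ell)}$ active children, and there are $\phi^{O(q\ell^2)}$ active blocks in total.
	A cluster at level $\ell$ has $\phi^{O(\ell)}$ vertices.
	Hence, $\Lambda$ has size $\phi^{O(q\ell^2)}$ and is computed within that time.

	The loops in \textsc{Solve} and \textsc{Descend} have $\phi^{O(q)}$ iterations
	and \textsc{Descend} has recursion depth at most $\ell+1$.
	The loop in \textsc{Sweep} has $\phi^{O(q\ell)} \cdot JK$ iterations.
	So one execution of \textsc{Solve} spends time $\phi^{O(q\ell)}$ in its own block
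	and makes that many calls to child blocks.
	Over all levels and all pairs of landmarks, this is $\phi^{O(q\ell^2)}$.
	The same bound holds for the size of $G^*$ and for running Dijkstra's algorithm on it.
	We have $q\ell^2 = O(\ell^3 k^{1/\ell})$.

	\emph{Space.}
	In a block of level $j$, a tree in stage $i$ serves at most $n_j r_i$ pairs.
	From (\ref{eq:sizes}), we get $\prod_{i \le \ell} r_i \le J^{2\ell+2} n^2$.
	By~\autoref{lem:det-tree}, the number of nodes in the block is therefore at most
	\begin{equation*}
		n_j^{O(\ell)} \cdot n^{O(1)} \cdot \phi^{O(q\ell)}.
	\end{equation*}
	A child is defined by two nodes, so the number of children obeys a bound of the same form.
	Again by (\ref{eq:sizes}), we have $\prod_{j \le \ell} n_j \le \Gamma^{2\ell+2} n^2 = \phi^{O(\ell^2)} n^2$.
	Multiplying over the levels shows that the whole oracle has $n^{O(\ell)} \phi^{O(\ell^3 \rho)}$ nodes.
	For $1 \le \ell \le \lceil \log k \rceil$, we have $\ell^2 \rho = O(k)$,
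	so the second factor is $\phi^{O(k\ell)} = n^{O(\ell)}$.
	Each node needs space $n^{O(1)}$ and construction time $n^{O(f)}$.
\end{proof}

\section{Randomized Distance Sensitivity Oracles}
\label{sec:rand}

The only step of the construction that is exponential in $f$ is the enumeration of replacement paths in~\autoref{lem:det-tree}.
We now build pivot trees without it.
We use iterative reweighting, in the manner of Clarkson~\cite{Cla95} and Brönnimann and Goodrich~\cite{BrGo95},
once for single pairs and once for the classes.
For a function $w$ on the vertices and $U \subseteq V$, let $w(U) = \sum_{x \in U} w(x)$.
The $w$\emph{-cost} of a path is the sum of $w$ over its interior.
In this section, we put $m = 2f \log n + 1$.

\begin{lemma}
\label{lem:probe}
	Given a pair $p = (u,v)$ and $w \colon V \to \{1, \dots, n\}$,
	one can compute in polynomial time a certificate $(\theta,W)$ for $p$
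	and a function $y \colon V \to \{1, \dots, n\}$ with $y \le w$ such that the following holds.
	\begin{enumerate}
		\item $y(V) \le (m+1)n$ and $w(W) \le (m+1)n$.
		\item $w(x) < n$ for all $x \in W$.
		\item Every proper $u$-$v$-path that is shorter than $\theta$ has $y$-cost at least $n$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Start with $y \equiv 1$ and repeat the following $m$ times.
	Compute a shortest path among the proper $u$-$v$-paths with $y$-cost less than $n$.
	The costs are positive integers, so dynamic programming over vertices and costs finds it in polynomial time.
	Then replace $y(x)$ by $\min\{2y(x), w(x)\}$ for all $x$ in its interior.
	Each step increases $y(V)$ by less than $n$, and no value of $y$ ever decreases.
	If there is no such path in some step, return $\theta = \infty$ and $W = \emptyset$.
	All claims hold in that case.

	Otherwise, let $\theta$ be the largest length among the $m$ paths,
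	and let $W$ contain the vertices that are interior to more than $\log n$ of them.
	If $W \cap X_F = \emptyset$, then $X_F$ meets the interiors of at most $2f \log n < m$ paths, so $(\theta,W)$ is a certificate.
	When a vertex $x \in W$ is used for the last time, it has already been updated $\log n$ times.
	Thus $y(x) = w(x)$, and this value is less than $n$ because $x$ is interior to the chosen path.
	This proves the first two clauses.
	A proper path shorter than $\theta$ was not eligible in the step that produced length $\theta$, which proves the third.
\end{proof}

\begin{lemma}
\label{lem:rand-tree}
	For all $\A$, $\Pi_1$, $\Pi_2$, and $q$, a pivot tree with $n^{O(q)}$ nodes can be constructed in time $n^{O(1)}$ per node.
	For any given constant $c$, the construction of each node fails with probability at most $2^{-c\phi^2}$.
\end{lemma}

\begin{proof}
	We follow the outline in~\autoref{sec:prelims} and describe a node $\nu$.
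	Every class $\C$ of the two partitions has its own cost function $w_\C$, initially $w_\C \equiv 1$.
	We run $\tau = 4f \log n + 1$ rounds.

	\emph{A round.}
	For $p \in \A_\nu$ with classes $\C_1 \in \Pi_1$ and $\C_2 \in \Pi_2$,
	apply~\autoref{lem:probe} with $w = \min\{w_{\C_1}, w_{\C_2}\}$.
	Let $\theta_p$, $W_p$, and $y_p$ be the results, and store the certificate.
	Split $W_p$ into $W_p^1$ and $W_p^2$ such that $w(x) = w_{\C_i}(x)$ for all $x \in W_p^i$.
	A vertex $x$ is \emph{overloaded} for a class $\C \in \Pi_i$
	if $x \in W_p^i$ holds for at least $\Delta_i$ pairs $p \in \C \cap \A_\nu$.
	For each $x$ and $i$, create a child of type $i$ that is selected by $x$.
	It contains the pairs $p$ with $x \in W_p^i$ for whose class in $\Pi_i$ the vertex $x$ is not overloaded.
	At the end of the round, double $w_\C(x)$ whenever $x$ is overloaded for $\C$.

	An overloaded vertex has $w_\C(x) < n$ by the second clause of~\autoref{lem:probe}.
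	So the costs stay at most $n$, and $x$ is overloaded for $\C$ in at most $\log n$ rounds.
	For $\C \in \Pi_i$, the total cost of the overloaded vertices in one round is at most
	\begin{equation*}
		\frac{1}{\Delta_i} \sum_{p \in \C \cap \A_\nu} w_\C(W_p^i)
		\le \frac{\beta_i}{\Delta_i} (m+1) n = \sigma_i^{1/q} (m+1) n.
	\end{equation*}
	After the last round, we thus have $w_\C(V) \le n + \tau (m+1) \sigma_i^{1/q} n$.

	\emph{Pivots.}
	Let $\gamma$ be a sufficiently large constant multiple of $\phi^2$.
	Draw independent uniform numbers $\xi_x \in [0,1]$ for all $x \in V$.
	The same numbers are used for all pairs of the node.
	A vertex $x$ that is not one of the two vertices of $p$ belongs to $Z_\nu(p)$
	if $\xi_x \le \gamma \, y_p(x)/n$ holds in some round.
	The expected size of $Z_\nu(p)$ is at most $\gamma \tau (m+1)$.
	Since $y_p \le w_\C$ for both classes $\C$ of $p$,
	every $x \in Z_\nu(\C)$ satisfies $\xi_x \le \gamma \, w_\C(x)/n$ for the final costs.
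	The expected size of $Z_\nu(\C)$ is hence at most $\gamma (1 + \tau (m+1) \sigma_i^{1/q})$.
	By Chernoff bounds, each of these sizes exceeds twice its bound with probability $e^{-\Omega(\gamma)}$.

	A proper path for $p$ that is shorter than $\theta_p$ in some round has $y_p$-cost at least $n$ in that round.
	Its interior misses $Z_\nu(p)$ with probability at most $e^{-\gamma}$.
	There are $n^{O(f)} = 2^{O(\phi)}$ replacement paths.
	By a union bound, with probability at least $1 - 2^{-c\phi^2}$,
	Property~1 holds and none of these replacement paths is missed.

	To verify $(\ast)$, fix $p$ and $F$.
	The at most $2f$ vertices of $X_F$ are overloaded for one of the two classes of $p$
	in at most $4f \log n < \tau$ rounds.
	Consider a round in which none of them is.
	If $d(p,F) < \theta_p$, then $P(p,F)$ has a pivot in its interior.
	Otherwise, either $W_p$ avoids $X_F$, or some $x \in X_F$ lies in a set $W_p^i$ and selects a child that contains $p$.

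	A node has at most $2n\tau$ children and the depth is less than $2q$, which gives $n^{O(q)}$ nodes.
\end{proof}

\begin{proof}[Proof of~\autoref{thm:rand}]
	Use the oracle of~\autoref{sec:det} with $\ell = \lceil \log k \rceil$ and the pivot trees of~\autoref{lem:rand-tree}.
	Then $\rho = 2$ and $q = O(\log k)$.
	The proofs of correctness and of the query time only rely on~\autoref{def:pivot-tree}.
	They give query time $\phi^{O(q\ell^2)} = \phi^{O(\log^3 k)}$.
	A block now has $n^{O(q\ell)}$ nodes and children.
	The oracle thus has $n^{O(q\ell^2)} = n^{O(\log^3 k)}$ nodes, and each is built in polynomial time.
	This number is $2^{O(\phi^2)}$ because $\log^3 k = O(\log n)$.
	Every node uses fresh random numbers, so for a large enough constant $c$ in~\autoref{lem:rand-tree},
	the probability that any node fails is at most $1/n$.
	If none fails, all queries are answered correctly.
\end{proof}

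\begin{proof}[Proof of~\autoref{cor:ranges}]
	If $f = n^{\varepsilon}$, then $k \le \lceil 1/\varepsilon \rceil$ and $\phi = O(f^2)$, and we apply~\autoref{thm:rand}.
	If $f$ is polylogarithmic, then $\log \phi = O(\log\log n)$.
	We apply~\autoref{thm:det} with a constant $\ell > 1/\delta$ for the first bound
	and with $\ell = \lceil \log k \rceil$ for the second.
\end{proof}

\end{document}
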